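\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,float,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\lmin}{\lambda_{\min}}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\begin{document}
\title{On the Convergence of the Generalized Power Method for Phase Synchronization Beyond the Semidefinite Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
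Phase synchronization asks for $n$ phases, given their pairwise relative phases in Gaussian noise of power $\sigma^2$. The maximum likelihood estimator (MLE) solves a non-convex quadratic problem. The generalized power method (GPM) and the semidefinite relaxation (SDR) are known to find it when $\sigma^2=O(n/\log n)$, and it has been open whether the MLE can be computed efficiently at any higher order of noise. We show that it can. If $\sigma^2\le(1-\epsilon)n/\log\log n$, then with high probability the MLE is the only second-order critical point, and the GPM converges to it linearly from almost every initial point. With a negative-curvature safeguard, it does so from every initial point after polynomially many iterations. We also prove two negative results. First, the SDR loses tightness sharply at $\sigma^2=n/\log n$, so that the GPM succeeds in a regime where the SDR fails. Second, our guarantee cannot be extended to $\sigma^2=cn$, however small the constant $c>0$ is. The main tool is an exact formula for the derivative of the expected number of local maximizers with respect to the signal strength.
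\end{abstract}

\section{Introduction}
Let $z^\star\in\T^n=\{z\in\C^n:|z_1|=\cdots=|z_n|=1\}$ be unknown, and suppose that we observe
\[ C=z^\star(z^\star)^H+\sigma W . \]
Here $W$ is Hermitian, with zero diagonal and independent standard complex normal entries above the diagonal. The task of estimating $z^\star$ up to a common phase is called phase synchronization~\cite{Sin11}. Its maximum likelihood estimator (MLE) is
\begin{equation}\label{QP}\tag{QP}
\hat z\in\arg\max_{z\in\T^n}\left\{f(z)=z^HCz\right\}.
\end{equation}

Two methods for this non-convex problem have received particular attention. The \emph{semidefinite relaxation} (SDR) maximizes $\tr(CX)$ over the matrices $X\succeq0$ with unit diagonal. Bandeira et al.~\cite{BBS17} proved that it is tight for $\sigma=O(n^{1/4})$. The \emph{generalized power method} (GPM)~\cite{JNRS10} alternates a matrix-vector product with entrywise normalization. Boumal~\cite{Bou16} proved that, started at the eigenvector estimator $v_C$ (the entrywise normalization of a leading eigenvector of $C$), it converges to $\hat z$ for $\sigma=O(n^{1/6})$. Liu, Yue, and So~\cite{LYS17} extended this to $\sigma=O(n^{1/4})$ and showed that the convergence is linear. Zhong and Boumal~\cite{ZB18} then treated both methods for $\sigma^2\le cn/\log n$, where $c$ is a small constant. They asked whether the logarithmic factor is needed to compute the MLE efficiently.

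To our knowledge, the order $n/\log n$ has not been improved. Zhang~\cite{Zha25} proved that the SDR is tight for $\sigma^2\le n/(9\log n)$ and bounded its distance to the MLE at higher noise. Gao and Zhang~\cite{GZ21} showed that the GPM is minimax optimal as an estimator whenever $\sigma^2=o(n)$, but this does not identify its limit. As for the landscape of Problem~\eqref{QP}, every second-order critical point is known to be globally optimal for $\sigma=O(n^{1/6})$~\cite{Bou16,LYS17}, and more generally when the dual certificate of the SDR is well conditioned~\cite{McR25}. All of these guarantees of global optimality require that certificate to be positive semidefinite.

Our first contribution is to dispense with the certificate. For $\sigma^2\le(1-\epsilon)n/\log\log n$, we show that with high probability Problem~\eqref{QP} has exactly one second-order critical point up to phase (Theorem~\ref{thm:land}). We deduce that the GPM converges linearly to the MLE from almost every initial point, and that a safeguarded version computes the MLE in polynomial time from every initial point (Theorem~\ref{thm:gpm}). Hence the factor $\log n$ in the question of~\cite{ZB18} is not needed.

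Our second contribution concerns the limits of the two methods. We locate the tightness threshold of the SDR at $\sigma^2=n/\log n$, including the constant (Theorem~\ref{thm:sdr}). We also disprove the natural conjecture that the landscape stays benign for all $\sigma\le c\sqrt n$ (Theorem~\ref{thm:neg}). The range $n/\log\log n\le\sigma^2\ll n$ remains open.

Several of our tools come from the study of spin glasses. The Kac--Rice formula has been used to prove that spherical models have trivial landscapes~\cite{FL14,BCNS22,HS23}. Instead of evaluating it asymptotically, we differentiate it. The inequality that controls the derivative is a finite-$n$ analogue of the de Almeida--Thouless stability condition~\cite{AT78}. It is known in physics that this condition fails at zero temperature for two-component spins; see~\cite{SY10}. Theorem~\ref{thm:neg} uses the cavity scheme of~\cite{ASS03}, together with Guerra's interpolation~\cite{Gue03} applied in the manner of Toninelli~\cite{Ton02}.

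We use the following notation. The symbol $\|\cdot\|$ denotes the Euclidean or operator norm, $\circ$ the entrywise product, $\one$ the all-ones vector, and $\mathbf e_j$ the $j$-th basis vector. We put $d_2(z,z')=\min_{\zeta\in\T}\|z-\zeta z'\|$. For a measure $\cM$, we write $\cM[h;\cA]=\int_\cA h\,d\cM$. ``With high probability'' means with probability tending to one.

\section{Preliminaries}
Conjugation by $\Diag(z^\star)$ preserves the law of $W$ and commutes with the GPM, so we take $z^\star=\one$. With $z=(e^{i\theta_j})_j$, put
\[ t=\frac{\sqrt n}{\sigma},\qquad A=\frac{C-I}{\sigma\sqrt n}=\frac tn(\one\one^T-I)+\frac W{\sqrt n},\qquad F(\theta)=\frac12z^HAz . \]
Then $F$ is an increasing affine function of $f$. We regard it as a function on the flat torus $\cQ$ of angle vectors modulo a common shift. The tangent space of $\cQ$ is $V=\one^\perp\subset\R^n$, and $P$ denotes the orthogonal projector onto $V$. Define real matrices $w,K$ by $w+iK=\Diag(\bar z)A\Diag(z)$, and let $r=w\one$. Then
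\[ \nabla F=K\one,\qquad -\nabla^2F=L:=\Diag(r)-w . \]
Determinants, adjugates, inverses, eigenvalues, and matrix inequalities for $L$ refer to its restriction to $V$. We extend operators on $V$ by zero on $\one$. Let $N$ be the number of second-order critical points in $\cQ$, i.e., points with $\nabla F=0$ and $L\succeq0$.

Algorithm~\ref{alg} is the GPM of~\cite{Bou16,LYS17} with one optional step added. Without that step we call it the \emph{plain} GPM.

\begin{algorithm}[H]
\caption{GPM for Problem~\eqref{QP}, with an optional safeguard}\label{alg}
\begin{algorithmic}[1]
\STATE input: matrix $C$, step size $\alpha>0$, initial point $z^0\in\T^n$
\FOR{$k=0,1,\ldots$}
\IF{the safeguard is on, $\|\nabla F(\theta^k)\|\le n^{-9}$, and $\lmin(L(\theta^k))<-n^{-3}$}
\STATE $\theta^{k+1}\gets\theta^k+n^{-4}u$, where $u$ is a unit eigenvector for $\lmin$ with $u^T\nabla F(\theta^k)\ge0$
\ELSE
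\STATE $y\gets(I+\frac\alpha nC)z^k$, and $z_j^{k+1}\gets y_j/|y_j|$ for all $j$ (keep $z^k_j$ if $y_j=0$)
\ENDIF
\ENDFOR
\end{algorithmic}
\end{algorithm}

For fixed $\theta$, the matrices $w$ and $K$ are independent. Their entries above the diagonal are independent normal variables of variance $1/(2n)$, with means given by $w^0+iK^0=\frac tn(\bar zz^T-I)$. Put
\[ \omega=w-w^0,\qquad\mu=K^0\one,\qquad d\varrho=\pi^{-(n-1)/2}e^{-\|\mu\|^2}d\theta . \]
The gradient $\nabla F$ has mean $\mu$ and covariance $P/2$, so the Kac--Rice formula reads as follows.

\begin{fact}[{\cite[Chapter 6]{AW09}}]\label{f:KR}
Almost surely, all critical points of $F$ on $\cQ$ are non-degenerate. For measurable $h=h(\theta,w,K)\ge0$,
\[ \E\sum_{\theta:\nabla F(\theta)=0}h=\int_\cQ\E\big[\,|\det L|\,h\;\big|\;K\one=0\big]\,d\varrho . \]
\end{fact}

The map $w\mapsto L$ is a linear bijection onto the symmetric operators on $V$. Let $\gamma_\theta$ be the density of $L$, and let $D(L)=\det L\cdot1_{\{L\succ0\}}$. Define
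\[ d\cM=D(L)\gamma_\theta(L)\,dL\,d\varrho . \]
By Fact~\ref{f:KR}, $\cM[\cA]$ is the expected number of local maximizers with $(\theta,w)\in\cA$. The total mass of $\cM$ is $Z(t):=\E N\ge1$.

\begin{fact}[{\cite{LYS17}; see also \cite[Theorem 4]{Bou16}}]\label{f:low}
If $\|\sigma W\|\le n^{2/3}/32768$ and $\|\sigma Wz^\star\|_\infty\le n/24$, then $N=1$.
\end{fact}

\begin{fact}[\cite{BBS17}]\label{f:cert}
For $z\in\T^n$, the matrix $zz^H$ solves the SDR if and only if $L-iK\succeq0$ at $z$. It is the only solution if, in addition, $L-iK$ has rank $n-1$.
\end{fact}

\begin{fact}\label{f:gauss}
\begin{enumerate}
\item[(a)] For an absolute constant $c>0$, all large $n$, and all $y\ge3$, we have $\Pr(\|W\|\ge y\sqrt n)\le e^{-cy^2n}$.
\item[(b)] \emph{(\cite{And55,Bor74})} A translation cannot increase the centered Gaussian measure of a symmetric convex set. Under a log-concave probability measure, the $L^4$-norm of a seminorm is at most an absolute constant times its $L^2$-norm.
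\item[(c)] \emph{(Sudakov--Fernique; see \cite{Cha05})} Of two continuous Gaussian processes on a compact set with the same mean function, the one whose increments have larger variances has the larger expected maximum.
\end{enumerate}
\end{fact}

\section{Landscape of the Problem}\label{sec:land}
\begin{theorem}\label{thm:land}
For every $\epsilon\in(0,1)$ there is an $n_0$ such that, if $n\ge n_0$ and $0<\sigma^2\le(1-\epsilon)n/\log\log n$, then
\[ \E N\le1+e^{-(1-\epsilon)n/\sigma^2}\le1+\frac1{\log n}. \]
In particular, with probability at least $1-1/\log n$, the MLE is the only second-order critical point of Problem~\eqref{QP} up to phase.
\end{theorem}

The difficulty is that, for $\sigma^2\gg n/\log n$, many of the numbers $r_j$ are small and $L$ is nearly singular. We first express $Z'(t)$ as an integral over singular Hessians. We then bound this integral by resampling one coordinate at a time.

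Let $dS$ be the surface measure, in the Frobenius metric, on the boundary of the cone $\{L\succeq0\}$. At almost every boundary point, the kernel of $L$ is spanned by a unit vector $u\in V$. The inner normal there is $uu^T$, and $\adj L=\det'(L)\,uu^T$, where $\det'$ is the product of the non-zero eigenvalues. Define
\[ d\cB={\det}'(L)\gamma_\theta(L)\,dS\,d\varrho . \]

\begin{proposition}\label{p:flux}
With $S=PK^0P$, we have
\[ tZ'(t)=-3\,\cB\Big[(u^T\mu)\sum_ju_j^2(Su)_j\Big],\qquad\text{and hence}\qquad|Z'(t)|\le\frac{6t}n\,\cB\big[|u^Tz|^2\big]. \]
\end{proposition}
\begin{proof}
Let $d_{jk}=\mathbf e_j-\mathbf e_k$, so that $L=\sum_{j<k}w_{jk}d_{jk}d_{jk}^T$. Put $B=\E L$, $\Gamma=\E D(L)$, and $\Gamma_1=\E[\adj(L)1_{\{L\succ0\}}]$. These are smooth functions of $w^0$, and $\Gamma_1$ is the gradient of $\Gamma$ with respect to $B$. Write $\partial_{jk}=\partial/\partial w^0_{jk}$. Since $\mu$ and $B$ are proportional to $t$,
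\[ tZ'=\int\big[\tr(B\Gamma_1)-2\|\mu\|^2\Gamma\big]\,d\varrho . \]
We have $\nabla_\theta\mu=-B$ and $\nabla_\theta w^0_{jk}=K^0_{jk}d_{jk}$. The divergence of the vector field $e^{-\|\mu\|^2}\Gamma_1\mu$ integrates to zero over $\cQ$, which gives
\[ 0=\int\Big[2\mu^TB\Gamma_1\mu-\tr(B\Gamma_1)+\sum_{j<k}K^0_{jk}\,d_{jk}^T(\partial_{jk}\Gamma_1)\mu\Big]\,d\varrho . \]
Gaussian integration by parts gives
\[ \Gamma P-B\Gamma_1=\E\big[(L-B)\adj(L)1_{\{L\succ0\}}\big]=\frac1{2n}\sum_{j<k}d_{jk}d_{jk}^T\,\partial_{jk}\Gamma_1 . \]
Add the first two identities and use the third. As $S_{jk}=K^0_{jk}-(\mu_j-\mu_k)/n$, we get
\[ tZ'=\int\sum_{j<k}S_{jk}\,d_{jk}^T(\partial_{jk}\Gamma_1)\mu\;d\varrho . \]
For any $d\in V$, the row vector $d^T\adj(L)$ is constant along the direction $dd^T$. The divergence theorem on the cone therefore leaves only a boundary term:
\[ d_{jk}^T(\partial_{jk}\Gamma_1)\mu=\int(u_j-u_k)^3(u^T\mu)\,{\det}'(L)\gamma_\theta(L)\,dS . \]
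Since $S$ is antisymmetric and $S\one=0$, we have $\sum_{j<k}S_{jk}(u_j-u_k)^3=-3\sum_ju_j^2(Su)_j$. This proves the identity. Finally, $K^0=\frac tn\Im(\bar zz^T)$ implies $|u^T\mu|\le t|u^Tz|$ and $|(Su)_j|\le\frac{2t}n|u^Tz|$.
\end{proof}

From here to the end of Section~\ref{sec:sdr}, we fix $\epsilon$ and a number $\delta\in(0,1/24]$ that is small in terms of $\epsilon$. We assume that $t^2\ge(\log\log n)/(1-\epsilon)$ and that $n$, hence also $t$, is large in terms of $\delta$. Implicit constants are absolute. Put
\[ \cR=\{\|\omega\|\le\delta^2t,\ \|\mu\|\le\delta^2t\sqrt n\},\qquad\tau=6\delta t, \]
and call the index $j$ \emph{weak} if $r_j\le\tau$.

\begin{proposition}\label{p:reg}
\begin{enumerate}
\item[(a)] For an absolute constant $c_0>0$,
\[ \cM[e^{\|\omega\|};\cR^c]+\cB[\cR^c]\le p_0:=e^{-c_0\delta^4t^2n}. \]
\item[(b)] On $\cR\cap\{L\succeq0\}$, we have $\tr L\le(1+\delta^2)tn$ and $\|Pz\|^2\le4\delta^2n$. Moreover, every complex vector $y\perp\one$ satisfies
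\begin{equation}\label{eq:weak}
\|y\|^2\le2\sum_{j\text{ weak}}|y_j|^2+\|Ly\|^2 .
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
(a) We have $\tr L=\one^Tw\one\le n(t+\|\omega\|)$, so $D(L)\le(2t+2\|\omega\|)^{n-1}$. Define $\cR'$ like $\cR$, but with the bound on $\|\omega\|$ halved. Fact~\ref{f:gauss}(a) and the factor $e^{-\|\mu\|^2}$ in $\varrho$ give $\cM[e^{\|\omega\|};\cR'^c]\le O(t)^ne^{-c\delta^4t^2n}$ for some absolute $c>0$.

For $L$ on the boundary and $0<s<1/n$, the map $(L,s)\mapsto L+sP$ is injective with Jacobian $1$. It adds $s/n$ to each off-diagonal entry of $\omega$; call the result $\omega'$. We have $\det(L+sP)\ge s\det'L$ and $\gamma_\theta(L)\le e^{\|\omega'\|}\gamma_\theta(L+sP)$. Hence $\cB[\cR^c]\le2n^2\cM[e^{\|\omega\|};\cR'^c]$. Since $t$ is large, (a) follows.

(b) The trace bound was shown above. Rotate $z$ so that $m=\frac1n\sum z_j\ge0$, and let $m_2=\frac1n\sum z_j^2$. Then
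\[ 0\le z^HLz\le tn\big(m^2-\tfrac12-\tfrac12|m_2|^2\big)+2\delta^2tn . \]
In particular, $m\ge1/2$. Since $\mu_j=-tm\sin\theta_j$, we get $\frac1n\sum\sin^2\theta_j\le4\delta^4$ and $|m_2|\ge1-8\delta^4$. Substituting back gives $\|Pz\|^2/n=1-m^2\le4\delta^2$.

As $w^0=\frac tn(\Re(zz^H)-I)$, it follows that $\|wy\|\le3\delta t\|y\|$ for $y\perp\one$. Thus $\|\Diag(r)y\|\le\|Ly\|+\frac\tau2\|y\|$. The part of $y$ on the non-weak indices therefore has squared norm at most $2\|Ly\|^2/\tau^2+\|y\|^2/2$, which yields~\eqref{eq:weak}.
\end{proof}

We now describe the resampling. Fix $j$, and put $n'=n-1$ and $\kappa=n/n'$. Let $V_j=\{y\in V:y_j=0\}$, with orthogonal projector $P_j$. Write
\[ (w_{jk})_{k\ne j}=\frac{r_j}{n'}\one+b\quad\text{with }b\in V_j,\qquad R=P_jLP_j|_{V_j}. \]
Then $(R,r_j,b)$ are linear coordinates for $w$. Indeed, for distinct $k,l\ne j$,
\begin{equation}\label{eq:coord}
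w_{kl}=-R_{kl}-\frac{b_k+b_l}{n'}-\frac{r_j}{n'^2}.
\end{equation}
The vector $x=\kappa P\mathbf e_j$ is orthogonal to $V_j$ and satisfies $\|x\|^2=\kappa$, $x^TLx=\kappa^2r_j$, and $P_jLx=-\kappa b$. When $R\succ0$, put
\[ s=r_j-b^TR^{-1}b,\qquad v=x+\kappa R^{-1}b . \]
By Schur complements, $L\succ0$ if and only if $R\succ0$ and $s>0$. In that case,
\begin{equation}\label{eq:schur}
\det L=\kappa s\det R,\qquad G:=L^{-1}=R^{-1}+\frac{vv^T}{\kappa^2s},\qquad G\mathbf e_j=\frac v{\kappa^2s},\qquad v_j=1 .
\end{equation}

We call $((\theta_k)_{k\ne j},R)$ the \emph{base} and $(\theta_j,r_j,b)$ the \emph{fiber} coordinates. On a fiber with $R\succ0$, the density of $\cM$ is a function of the base times
\[ s_+\,e^{-\cE},\qquad\text{where}\quad\cE=\|\mu\|^2+n\sum_{k<l}\omega_{kl}^2 . \]
The measure $\kappa^4u_j^4\,\cB$ has the same description, with $s_+ds$ replaced by a unit mass at $s=0$. To see this, note that increasing $s$ moves $L$ in the direction $xx^T$, whose normal component is $\kappa^2u_j^2$. So at a boundary point with $u_j\neq0$ we have $dL=\kappa^2u_j^2\,dS\,ds$ and $\partial_s\det L=\kappa^2u_j^2\det'L$. At such a point, $v=u/u_j$.

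Call a base \emph{regular} if $R\succ0$ and its fiber meets $\cR\cap\{L\succeq0,\ r_j\le2t\}$.

\begin{proposition}\label{p:fiber}
Fix a regular base and a symmetric convex set $\cS\subset V_j$. Let $h=1$ or $h=1+|v^Tz|^2$. Then there are an origin for the angle $\theta_j$ and a number $\Lambda\ge0$ such that, for all $\theta_j$ and all $r_j\in[0,3t]$,
\[ \int_\cS he^{-\cE}\,db=\Lambda\exp\big(-|r_je^{i\theta_j}-t|^2+O(\delta t^2)\big). \]
\end{proposition}
\begin{proof}
Let $\tilde\omega_{kl}=-R_{kl}-w^0_{kl}$ for distinct $k,l\ne j$, and let $q$ be the vector of row sums of $\tilde\omega$. For $k\ne j$, let $\mu'_k=\mu_k-K^0_{kj}$. These quantities depend only on the base. Evaluate them at a point of the fiber that witnesses regularity, where $\|b\|\le t$. By~\eqref{eq:coord} and Proposition~\ref{p:reg}(b), after a common rotation,
\[ \|q\|\le\delta t\sqrt n,\qquad\|\mu'\|\le\delta t\sqrt n,\qquad\sum_{k\ne j}|z_k-1|^2\le8\delta^2n . \]
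Thus, on the whole fiber, the vector $y^0=(w^0_{jk})_{k\ne j}$ satisfies $\one^Ty^0=t\cos\theta_j+O(\delta t)$ and $\|P_jy^0\|=O(\delta t/\sqrt n)$. Likewise, $\mu_j=-t\sin\theta_j+O(\delta t)$. Up to errors $O(\delta t^2)$, the three parts of $\cE$ are therefore
\begin{align*}
\|\mu\|^2&=\|\mu'\|^2+t^2\sin^2\theta_j,\\
n\sum_{k\ne j}\omega_{jk}^2&=(r_j-t\cos\theta_j)^2+n\|b\|^2-2n\,b^Ty^0,\\
n\sum_{k<l;\ k,l\ne j}\omega_{kl}^2&=n\sum_{k<l}\tilde\omega_{kl}^2+\frac{n(n'-2)}{n'^2}\|b\|^2-2\kappa\,b^Tq .
\end{align*}
Hence
\[ \cE=\text{const}+|r_je^{i\theta_j}-t|^2+\nu\|b\|^2-2\ell^Tb+O(\delta t^2), \]
where $\nu\ge n$ is a constant and $\ell=\ell(\theta_j)\in V_j$ has norm $O(\delta t\sqrt n)$.

Since $|x^Tz|\le2$, the function $h$ is within an absolute factor of $h_0=1$ or of $h_0=1+|b^TR^{-1}z|^2$, respectively. Neither depends on $(\theta_j,r_j)$. We may assume that $\cS$ has positive volume. Let $\langle\cdot\rangle$ denote the average over $\cS$ with weight $e^{-\nu\|b\|^2}$. By symmetry, the Cauchy--Schwarz inequality, and Fact~\ref{f:gauss}(b),
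\[ \langle h_0\rangle\le\langle h_0e^{2\ell^Tb}\rangle\le\langle h_0^2\rangle^{1/2}\langle e^{4\ell^Tb}\rangle^{1/2}\le O(1)\langle h_0\rangle\,e^{2\|\ell\|^2/\nu}. \]
As $\|\ell\|^2/\nu=O(\delta^2t^2)$, the claim follows.
\end{proof}

\begin{proposition}\label{p:comp}
Let $p=e^{-(1-\epsilon/2)t^2}$, and let $h$ be as in Proposition~\ref{p:fiber}. Let $\cA$ be the event that the base lies in a given set of regular bases and that $b$ lies in a symmetric convex subset of $\{b^TR^{-1}b\le t/2\}$ depending only on the base. Put $\cA^+=\cA\cap\{t\le r_j\le t+1\}$. Then, for every $\phi\ge0$,
\begin{align}
\cM[\phi(s)h;\cA,\ r_j\le\tau]&\le p\,\cM[h;\cA^+]\int_0^\tau s\phi(s)\,ds,\label{eq:compM}\\
\cB[u_j^4h;\cA,\ r_j\le\tau]&\le p\,\cM[h;\cA^+].\label{eq:compB}
\end{align}
Consequently, for $0<a\le1/2$,
\begin{equation}\label{eq:tail}
\cM[\lmin(L)\le a]\le p_0+8n^3a^2pZ .
\end{equation}
\end{proposition}
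\begin{proof}
We compare the two sides on each fiber. On the left, $|r_je^{i\theta_j}-t|^2=t^2+O(\delta t^2)$. For each $b$, we bound the integral of $s\phi(s)$ over $r_j\le\tau$ by $\int_0^\tau s\phi(s)ds$, and then we apply Proposition~\ref{p:fiber}. On the right, we keep only $|\theta_j|\le1/t$. There, $s\ge t/2$ and $|r_je^{i\theta_j}-t|=O(1)$. The ratio is thus at most $e^{-t^2+O(\delta t^2)}\le p$ in both inequalities.

Now suppose that $0<\lmin(L)\le a$ on $\cR$. Applying~\eqref{eq:weak} to a unit eigenvector $u$ gives a weak $j$ with $u_j^2\ge1/(4n)$. Then $G_{jj}\ge1/(4na)$, so $s\le4na$ by~\eqref{eq:schur}. Also, the base is regular and $b^TR^{-1}b\le\tau\le t/2$. Apply~\eqref{eq:compM} with $h=1$ and $\phi=1_{[0,4na]}$, and sum over $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:land}]
Let $\eta=n^{-3}$. Let $\cA_j$ be the event that the base for the index $j$ is regular, $R\succ\eta I$, and $b^T(R-\eta I)^{-1}b\le t/2$. With $h_j=1+|v^Tz|^2$, define the finite quantities
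\[ X=\cM\big[\|Gz\|^2;\ L\succ\eta I\big],\qquad Y=\sum_j\cM[h_j;\cA_j^+]. \]
Note that $L\succ\eta I$ if and only if $R\succ\eta I$ and $r_j>\eta/\kappa+b^T(R-\eta I)^{-1}b$.

On $\cA_j^+$, we therefore have $L\succ\eta I$. Also, $|v^Tz|=\kappa^2s|(Gz)_j|$ with $s\le t+1$. Hence
\[ Y\le nZ+2t^2X . \]
Conversely, suppose that $L\succ\eta I$ on $\cR$ and that $j$ is weak. Then $\cA_j$ holds, $s\ge\eta/2$, and $|(Gz)_j|^2\le h_j/s^2$. Apply~\eqref{eq:weak} to $y=Gz$, and then~\eqref{eq:compM} with $\phi(s)=s^{-2}1_{\{s\ge\eta/2\}}$. This gives
\[ X\le n^7p_0+nZ+2p\log(2\tau/\eta)\,Y . \]
Our hypothesis says that $\log n\le e^{(1-\epsilon)t^2}$, so
\begin{equation}\label{eq:key}
4t^2p\log(2\tau/\eta)\le\tfrac12 .
\end{equation}
Combining the last three displays yields $Y\le10t^2nZ$.

We turn to $\cB$. On $\cR$, inequality~\eqref{eq:weak} shows that the weak indices with $u_j^2\ge1/(4n)$ carry at least a quarter of $\|u\|^2$. Therefore
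\[ \cB[|u^Tz|^2]\le np_0+4\sum_j\cB\big[u_j^4|v^Tz|^2;\ \cR,\ r_j\le\tau,\ u_j^2\ge\tfrac1{4n}\big]. \]
If $R\succ2\eta I$, then $b^T(R-\eta I)^{-1}b\le2\tau\le t/2$, so $\cA_j$ holds. By~\eqref{eq:compB}, these bases contribute at most $4pY$. For the other bases, we use $|v^Tz|^2\le4n^2$ and~\eqref{eq:compB} with $h=1$. Since $\lmin(L)\le\lmin(R)\le2\eta$ on their fibers, they contribute at most $16n^3p\,\cM[\lmin(L)\le2\eta]$, which is $O(pZ)$ by~\eqref{eq:tail}. Proposition~\ref{p:flux} now gives
\[ |(\log Z)'(t)|=O\big(t^3e^{-(1-\epsilon/2)t^2}\big)\qquad\text{whenever }t^2\ge\frac{\log\log n}{1-\epsilon}. \]
For fixed $n$, B\'ezout's theorem bounds $N$ almost surely by a constant. Hence $Z(t)\to1$ as $t\to\infty$, by Fact~\ref{f:low} and dominated convergence. Integrating from $t$ to infinity gives $\log Z(t)=O(t^2p)$, and the theorem follows.
\end{proof}

\section{Convergence Rate of the GPM}
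\begin{theorem}\label{thm:gpm}
Fix $\epsilon\in(0,1)$, and let $n$ be large. Suppose that (i) $1\le\sigma^2\le(1-\epsilon)n/\log\log n$ and (ii) $1\le\alpha\le\sqrt n/(4\sigma)$. Put $\lambda=1-1/(2n^3)$. With probability $1-O(1/\log n)$, the MLE $\hat z$ is unique up to phase, and the iterates of Algorithm~\ref{alg} satisfy
\[ f(\hat z)-f(z^{k+1})\le\lambda\big(f(\hat z)-f(z^k)\big),\qquad d_2(z^k,\hat z)\le\lambda^{(k-k_0)/2} \]
for all $k\ge k_0$, in each of the following cases:
\begin{enumerate}
\item[(a)] for the plain GPM and almost every $z^0\in\T^n$, with a finite $k_0$ that depends on $C$ and $z^0$;
\item[(b)] for the safeguarded GPM and every $z^0\in\T^n$, with $k_0=O(n^{21})$.
\end{enumerate}
\end{theorem}

Part (a) covers a uniformly random start. It also covers the eigenvector estimator when that is computed by finitely many power iterations from a Gaussian vector, since the result has a density on $\T^n$. The exact point $v_C$ is covered by part (b) only. The condition $\sigma\ge1$ serves to make the exponents explicit, and we have not tried to optimize them. Smaller noise is treated in~\cite{LYS17,ZB18}.

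Let $\mathcal W$ be the event $\|W\|\le3\sqrt n$. On $\mathcal W$, we have $\sum_k|A_{jk}|\le4\sqrt n$ for each $j$, since $t\le\sqrt n$. So $\theta\mapsto L(\theta)$ is $n$-Lipschitz in operator norm. We need a robust form of Theorem~\ref{thm:land}. Write $\hat\theta\in\cQ$ for the MLE.

\begin{proposition}\label{p:robust}
Under assumption (i), the following hold with probability $1-O(1/\log n)$: $\mathcal W$ occurs, $N=1$, $L(\hat\theta)\succeq n^{-2}I$, and every $\theta$ with $\|\nabla F(\theta)\|\le n^{-9}$ and $L(\theta)\succeq-n^{-3}I$ lies within distance $n^{-4}$ of $\hat\theta$.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:land} and~\eqref{eq:tail}, only the last claim needs proof. Let $\eta=n^{-3}$ and $\rho=n^{-4}/2$. Let $\mathbb B$ be the ball of radius $\eta\rho$ about $0$ in $V$, and set
\[ \tilde N=\frac1{{\rm vol}(\mathbb B)}\int_\cQ1_{\{\nabla F\in\mathbb B\}}\,D(L+3\eta P)\,d\theta . \]
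On $\mathbb B$, the density of $\nabla F$ is at most $e^{2\eta\rho\|\mu\|}\le e^{n^{-6}}$ times its value at $0$. Also, $\gamma_\theta(L-3\eta P)\le e^{3n\eta\|\omega\|}\gamma_\theta(L)$. Since $\nabla F$ and $L$ are independent, Proposition~\ref{p:reg}(a) gives $\E\tilde N\le(1+O(1/n))Z+2p_0=1+O(1/\log n)$.

Suppose that $\mathcal W$ occurs and that $\theta$ satisfies the two inequalities in the statement. For $y\in V$ with $\|y\|\le\rho$, put
\[ \Delta(y)=\nabla F(\theta)-\nabla F(\theta+y),\qquad\Phi(y)=\Delta(y)+3\eta y . \]
The Jacobian of $\Phi$ is $L(\theta+y)+3\eta P\succeq\frac32\eta I$. So $\Phi$ is injective and its image contains $\mathbb B$. Moreover, $y^T\Delta(y)\ge-\frac32\eta\|y\|^2$, which implies $\|\Delta(y)\|\le\|\Phi(y)\|$. By a change of variables, the ball of radius $\rho$ about $\theta$ contributes to $\tilde N$ at least
\[ \Big(1-\frac{\|\nabla F(\theta)\|}{\eta\rho}\Big)^{n-1}. \]
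This is at least $1/2$, and it equals $1$ for $\theta=\hat\theta$. Thus $\tilde N\ge1$ on $\mathcal W$, and $\tilde N\ge3/2$ if in addition the last claim fails. The bound on $\E\tilde N$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gpm}]
We work on the event in Proposition~\ref{p:robust}. The matrix $I+\frac\alpha nC$ is a positive multiple of $\tilde A=A+aI$, where $a=t/n+t/\alpha$. Assumption (ii) gives $\tilde A\succeq I$. For $y=\tilde Az$, we have $|y_j|\le n$ and $\Im(\bar z_jy_j)=(\nabla F)_j$. Hence a plain step $z\mapsto z^+$ increases $F$ by at least
\begin{equation}\label{eq:ascent}
\sum_j\big(|y_j|-\Re(\bar z_jy_j)\big)+\frac12\|z^+-z\|^2\ \ge\ \frac{\|\nabla F\|^2}{2n}+\frac12\|z^+-z\|^2 .
\end{equation}
By Taylor's theorem, a safeguard step increases $F$ by at least $n^{-11}/3$.

Let $U$ be the open ball of radius $n^{-3}/2$ about $\hat\theta$. On its closure, $L\succeq\frac12n^{-2}I$, and so
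\[ \frac{{\rm dist}(\theta,\hat\theta)^2}{4n^2}\le F(\hat\theta)-F(\theta)\le n^2\|\nabla F(\theta)\|^2 . \]
The set $U_0=\{F\ge F(\hat\theta)-n^{-9}\}$ misses the boundary of $U$. It is contained in $U$, since otherwise there would be a second local maximizer. Once an iterate is in $U_0$, all later iterates are in $U_0$ and all later steps are plain. The last display and~\eqref{eq:ascent} then give both claimed inequalities. It remains to show that the iterates reach $U_0$.

(b) Each step gains at least $n^{-19}/2$ until a point with $\|\nabla F\|\le n^{-9}$ and $L\succeq-n^{-3}I$ is reached. Such a point lies in $U_0$ by Proposition~\ref{p:robust}. The range of $F$ has length $O(n^{3/2})$, so $k_0=O(n^{21})$.

(a) We use the stable manifold argument; cf.~\cite{LPP19}. By Fact~\ref{f:KR}, almost surely there are finitely many critical points, all are non-degenerate, and none has $r_j+a=0$ for any $j$. The left side of~\eqref{eq:ascent} tends to zero along the iterates. Hence they converge in $\cQ$ to a critical point with $r_j+a>0$ for all $j$.

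Let $T$ be the plain step. It is smooth outside the null set where some $y_j$ vanishes. In angles, its Jacobian has entries $\Re(\bar y_j\tilde A_{jk}z_k)/|y_j|^2$. A critical point with all $r_j+a>0$ is a fixed point of $T$, and the Jacobian there is
\begin{equation}\label{eq:jac}
\Diag(r+a\one)^{-1}(w+aI)=I-\Diag(r+a\one)^{-1}L .
\end{equation}
This is invertible because $w+aI\succ0$. If the point is not $\hat\theta$, then $L$ has a negative eigenvalue, so~\eqref{eq:jac} has an eigenvalue greater than $1$. By the center-stable manifold theorem~\cite[Theorem III.7]{Shu87}, the points whose orbits remain in a small neighborhood of it form a null set.

Finally, the Jacobian determinant of $T$ is a trigonometric polynomial divided by $\prod_j|y_j|^2$, and it is non-zero at $\hat\theta$. So it is non-zero almost everywhere, and preimages of null sets under $T$ are null. Thus almost every orbit converges to $\hat\theta$ and enters $U_0$.
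\end{proof}

\section{Tightness Threshold of the SDR}\label{sec:sdr}
The next result shows that Theorems~\ref{thm:land} and~\ref{thm:gpm} cannot be obtained from the dual certificate.

\begin{theorem}\label{thm:sdr}
Fix $\epsilon\in(0,1)$. The following hold with high probability.
\begin{enumerate}
\item[(a)] If $\sigma^2\le(1-\epsilon)n/\log n$, then $\hat z\hat z^H$ is the only solution of the SDR.
\item[(b)] If $(1+\epsilon)n/\log n\le\sigma^2\le(1-\epsilon)n/\log\log n$, then the SDR has no solution of rank one.
\end{enumerate}
\end{theorem}
\begin{proof}
In both cases, $Z\le2$ by Theorem~\ref{thm:land}.

(a) By~\eqref{eq:compM}, we have $\cM[\cR,\text{ some $j$ is weak}]\le np\tau^2Z=o(1)$. So with high probability the MLE lies in $\cR$, has no weak index, and $\mathcal W$ occurs. For a complex unit vector $y\perp\one$, Proposition~\ref{p:reg}(b) then gives
\[ y^H(w+iK)y\le\tfrac tn|z^Ty|^2+3\le4\delta^2t+3<\tau<\min_jr_j . \]
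As $(L-iK)\one=0$, Fact~\ref{f:cert} applies.

(b) Let $a=1/(20t)$, and let $u$ be a unit eigenvector for $\lmin(L)>0$. If $L-iK\succeq0$, then testing this matrix on $u+iGKu$ gives $\lmin(L)\ge(Ku)^TG(Ku)$. Given $w$ and $K\one=0$, the vector $Ku$ is Gaussian with covariance $(P-uu^T)/(2n)$. On $\cR$, the trace bound shows that at least $n/2$ further eigenvalues of $L$ are at most $4t$. Hence $(Ku)^TG(Ku)\ge a$ with conditional probability $1-o(1)$, uniformly on $\cR$. By Facts~\ref{f:KR} and~\ref{f:cert}, it suffices to prove that $\cM[\cR,\ L\succeq aI]=o(1)$.

Let $\mathcal C_j$ be the event that the base for $j$ is regular, $R\succeq aI$, and $b^TR^{-1}b\le2t$. Let $\mathcal D_j=\mathcal C_j\cap\{a/8\le s\le a/4\}$. By Proposition~\ref{p:fiber}, restricting to $|\theta_j|\le1/t$ on the right,
\[ \cM[\mathcal C_j,\ r_j\le2t]\le e^{t^2+O(\delta t^2)}\cM[\mathcal D_j]. \]
On $\cR\cap\{L\succeq aI\}$, the trace bound gives at least $n/3$ indices with $r_j\le2t$, and $\mathcal C_j$ holds for each of them.

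On the other hand, a point belongs to $O(t^2)$ of the events $\mathcal D_k$. Indeed, on $\mathcal D_j$ the vector $v$ for the index $j$ has $\|v\|^2=O(t^2)$, and~\eqref{eq:schur} gives $G_{kk}\le(1+8v_k^2)/a$. On $\mathcal D_k$ we have $G_{kk}\ge3/a$, which forces $v_k^2\ge1/4$. Summing over $j$, we get
\[ \cM[\cR,\ L\succeq aI]\le n^{-1}e^{t^2+O(\delta t^2)}Z . \]
This is $o(1)$ because $t^2\le(\log n)/(1+\epsilon)$ and $\delta$ is small.
\end{proof}

\section{Spurious Local Maximizers at Noise of Order $\sqrt n$}
One might hope to remove the factor $\log\log n$ as well. This is impossible.

\begin{theorem}\label{thm:neg}
There is a $t_0$ such that, for every fixed $t\ge t_0$ and $\sigma=\sqrt n/t$,
\[ \limsup_{n\to\infty}\Pr(N\ge2)>0 . \]
\end{theorem}

By~\eqref{eq:jac}, on $\mathcal W$ each local maximizer attracts an open set of initial points of the plain GPM. Almost surely, distinct local maximizers have distinct values, so only one is optimal. Thus neither Theorem~\ref{thm:land} nor Theorem~\ref{thm:gpm}(a) holds with high probability in this regime.

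The idea of the proof is that uniqueness forces the maximizer to be stable under the addition of one coordinate. Stability makes the optimal value grow at a rate that an interpolation bound rules out.

In this section, $t$ is a large constant. Implicit constants may depend on $t$, except in $O(1/t)$ and $O(n/t)$. Let $\xi,\xi'$ be independent standard complex normal variables, and let $g,g'$ be independent standard complex normal vectors in $\C^n$. For $y\in\T^n$, put $m(y)=\one^Ty/n$ and
\begin{gather*}
H_n(y)=tn|m(y)|^2+\frac{y^HWy}{\sqrt n},\qquad E_n=\E\max H_n=O(n),\\
H(y)=y^HBy,\qquad B=\frac{t\one\one^T}{n+1}+\frac W{\sqrt{n+1}},\qquad\langle g,y\rangle=\frac{2\Re(g^Hy)}{\sqrt{n+1}} .
\end{gather*}
Note that $H_n=2F+t$. The objective in dimension $n+1$ can be written as
\[ H_{n+1}(y,\zeta)=H(y)+\langle\zeta g,y\rangle+\frac{2tn}{n+1}\Re\big(\bar\zeta m(y)\big)+\frac t{n+1},\qquad\zeta\in\T . \]

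The event that $\|W\|>3\sqrt n$ or $\|g\|>2\sqrt n$ is exponentially unlikely and contributes $o(1)$ to the expectations below. Outside it, every $y$ with $H(y)\ge\max H-n$ has $|m(y)|\ge1-O(1/t)$. After a rotation, we may therefore maximize over
\[ \cY=\{y\in\T^n:m(y)\in[1/2,1]\}. \]
Let $y^*$ maximize $H$ on $\cY$, and put $H^*=H(y^*)$ and $m^*=m(y^*)$. Define
\[ \Psi(g)=\max_{y\in\cY}\big[H(y)+\langle g,y\rangle\big],\qquad\varphi(m)=2\E|tm+\xi|-tm^2 . \]
The function $\Psi$ is convex and $2$-Lipschitz. For almost every $g$, the maximizer $y(g)$ is unique and $\partial\Psi/\partial\bar g=y(g)/\sqrt{n+1}$.

\begin{proposition}\label{p:guerra}
There is a $c=c(t)>0$ such that $E_n\le n(\E\varphi(m^*)-c)$ for all large $n$.
\end{proposition}
\begin{proof}
Fix $m\in[0,1]$, $q\in(0,1)$, and $0<\gamma<\beta$. For $s\in[0,1]$, let $\mathcal Z_s$ be the average over $y\in\T^n$ of
\[ \exp\Big(\beta\Big[2tm\Re(\one^Ty)+\sqrt{s/n}\,y^HWy+2\sqrt{1-s}\,\Re\big((\sqrt q\,g+\sqrt{1-q}\,g')^Hy\big)\Big]\Big). \]
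Let $\E'$ denote expectation over the primed variable. In terms of $o=y^Hy'/n$, the processes $y^HWy/\sqrt n$ and $2\Re(g^Hy)$ have covariances $n|o|^2-1$ and $2n\Re o$. Gaussian integration by parts gives, as in~\cite{Gue03},
\[ \frac d{ds}\,\frac1\gamma\E\log\E'\mathcal Z_s^{\gamma/\beta}=-\frac n2\,\E\Big[\gamma(1-q^2)+(\beta-\gamma)\langle|o-1|^2\rangle_1+\gamma\langle|o-q|^2\rangle_2\Big]. \]
Here $y$ and $y'$ are Gibbs samples, and $g'$ is drawn from its law tilted by $\mathcal Z_s^{\gamma/\beta}$. The two samples share $g'$ in $\langle\cdot\rangle_1$ and use independent copies of it in $\langle\cdot\rangle_2$.

Drop the last two terms and let $\beta\to\infty$. With $M(m)=\max_y[2tm\Re(\one^Ty)+y^HWy/\sqrt n]$ and $h=tm+\sqrt q\,\xi+\sqrt{1-q}\,\xi'$, we obtain
\begin{align*}
\frac{\E M(m)}n&\le\frac1\gamma\E\log\E'e^{2\gamma|h|}-\frac\gamma2(1-q^2)\\
&=2\E|tm+\xi|+\frac\gamma2\Big[\E\,{\rm Var}'(2|h|)-(1-q^2)\Big]+o(\gamma)\qquad(\gamma\to0).
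\end{align*}
Let $\zeta_\rho$ be the phase of $tm+\rho\xi+\sqrt{1-\rho^2}\,\xi'$. By the Gaussian covariance identity, the last bracket equals
\[ \int_q^1\Big(2(1-\rho)-\E|\zeta_\rho-\zeta_1|^2\Big)\,d\rho . \]
By Fatou's lemma,
\[ \liminf_{\rho\to1}\frac{\E|\zeta_\rho-\zeta_1|^2}{1-\rho}\ge\E|tm+\xi|^{-2}=\infty . \]
So the bracket is negative for $q$ near $1$. Taking $\gamma$ small gives $\E M(m)/n\le2\E|tm+\xi|-c(m)$, with $c(m)>0$ independent of $n$.

Both $M(m)/n$ and $2\E|tm+\xi|$ are $2t$-Lipschitz in $m$. By compactness, $c(m)$ can be taken constant. By Gaussian concentration, $\E\sup_m|M(m)-\E M(m)|=o(n)$. Finally, $E_n=\E H_n(y^*)+O(1)$ and $H_n(y^*)\le M(m^*)-tn(m^*)^2$.
\end{proof}

\begin{proposition}\label{p:near}
\begin{enumerate}
\item[(a)] The variable $\Xi=\Psi(2g)-H^*-\langle2g,y^*\rangle\ge0$ has bounded mean.
\item[(b)] If $y$ maximizes $H+\langle g,\cdot\rangle+\chi$ on $\cY$, where $\sup|\chi|=O(1)$, then with high probability $H(y)\ge H^*-n^{1/4}$ and $m(y)=m^*+o(1)$.
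\item[(c)] $E_n\le\E\Psi(g)+t\,\E(m^*)^2+o(1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $W'$ be an independent copy of $W$. The increments of $y^HW'y$ have variance $\|yy^H-y'y'^H\|_F^2$.

(a) On $\cY$, we have $yy^H\one=n\,m(y)y$, and hence
\[ \|y-y'\|^2\le4\|m(y)y-m(y')y'\|^2\le\tfrac4n\|yy^H-y'y'^H\|_F^2 . \]
By Fact~\ref{f:gauss}(c), $\E\Psi(2g)\le\E\max_\cY[H+6y^HW'y/n]$. In law, the added term multiplies the noise in $H$ by $1+O(1/n)$. So the right side is $\E H^*+O(1)$.

(b) Put $l=\langle g,y-y^*\rangle$. Then $H(y)+l\ge H^*-O(1)$ and $H(y)+2l\le H^*+\Xi$. Thus $H(y)\ge H^*-\Xi-O(1)$, and the first claim follows from (a).

Next, separate the component of $W$ along $\one\one^T-I$. Up to a constant, this gives $H=H^\circ+xc_nm(y)^2$ on $\cY$, where $x$ is a standard real normal variable independent of $H^\circ$ and $c_n\sim\sqrt n$. The maximum $\phi(x)$ of this expression is convex in $x$, with $0\le\phi'\le c_n$. For any $a>0$, every $y$ within $n^{1/4}$ of the maximum satisfies
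\[ \phi'(x-a)-n^{1/4}/a\le c_nm(y)^2\le\phi'(x+a)+n^{1/4}/a . \]
Since $\E[\phi'(x+a)-\phi'(x-a)]\le ac_n$, the choice $a=n^{-1/8}$ proves the second claim.

(c) The process $H_n$ has the law of $H+\frac{tn}{n+1}|m(y)|^2+y^HW'y/\sqrt{n(n+1)}$. Since $\|yy^H-y'y'^H\|_F^2\le2n\|y-y'\|^2$, Fact~\ref{f:gauss}(c) lets us replace the last term by $\langle g,y\rangle$. Now apply (b).
\end{proof}

For $c\in\C$, let $\psi_c(\zeta)$ be the maximum of $H_{n+1}(y,\zeta)$ over $y\in\cY$, with $g$ replaced by $g+\bar c\one/\sqrt n$. By Proposition~\ref{p:near}(b), for fixed $c$ and $\zeta$,
\begin{equation}\label{eq:profile}
\psi_c(\zeta)=\Psi(\zeta g)+2m^*\Re\big(\bar\zeta(t+c)\big)+o(1).
\end{equation}
The error is bounded, so this holds in $L^1$.

\begin{proposition}\label{p:stable}
Suppose that $\Pr(N\ge2)\to0$. Then $\Psi(g)=\E_g\Psi+2\Re(g^HY)+o(1)$ in $L^2$, where $Y$ depends only on $W$ and $\|Y\|\to1$ in $L^2$.
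\end{proposition}
\begin{proof}
\emph{Step 1: $\zeta\mapsto\Psi(\zeta g)$ is nearly a trigonometric polynomial of degree one.}
The shift defining $\psi_c$ changes the law of $g$ by a density that is bounded in $L^2$. So for each fixed $c$, the shifted problem has a unique local maximizer with high probability. Its superlevel sets, taken modulo phase, are then connected. At levels above $\min\psi_c$, the continuous map $(y,\zeta)\mapsto\zeta\overline{m(y)}/|m(y)|$ sends them onto the superlevel sets of $\psi_c$. Hence, for four fixed points $\zeta_1,\ldots,\zeta_4$ in cyclic order, the values of $\psi_c$ at $\zeta_1,\zeta_3$ cannot both be above, or both be below, its two values at $\zeta_2,\zeta_4$.

Let $J(g)=\sum_ka_k\Psi(\zeta_kg)$, where the fixed real numbers $a_k$ satisfy $\sum a_k=\sum a_k\zeta_k=0$. The chords $\zeta_1\zeta_3$ and $\zeta_2\zeta_4$ cross. So there is a random $c$ for which the main term in~\eqref{eq:profile} takes one value $x_1$ at $\zeta_1,\zeta_3$ and one value $x_2$ at $\zeta_2,\zeta_4$. Then $J=(a_1+a_3)(x_1-x_2)$. This $c$ is bounded in probability, because $m^*\ge1/2$ and ${\rm Var}_g\Psi\le2$. Approximate it by a point of a fixed, sufficiently fine finite net. The previous paragraph then shows that $J\to0$ in probability.

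\emph{Step 2: the same holds for the gradient.}
Let $\mathcal L=\frac12\Delta-g\cdot\nabla$, in real coordinates. By convexity, $\Delta\Psi$ is a non-negative measure, and
\[ \Psi(g)-\Psi(0)\le g\cdot\nabla\Psi(g)\le\Psi(2g)-\Psi(g). \]
Proposition~\ref{p:near}(a) thus gives $\E|g\cdot\nabla\Psi|=O(1)$. Since $\frac12\E\Delta\Psi=\E[g\cdot\nabla\Psi]$, the measure $\mathcal L\Psi$, weighted by the Gaussian density, has bounded expected total variation. So does $\mathcal LJ$. Integrating $\mathcal LJ$ against the truncation of $J$ to $[-a,a]$ gives $\E[\|\nabla J\|^2;|J|<a]=O(a)$ for every $a>0$. As $\nabla J$ is bounded, $\E\|\nabla J\|^2\to0$.

Write $\approx$ for equality up to a vector of norm $o(\sqrt n)$ in $L^2$, where $\zeta$ is uniform on $\T$. The gradient of $g\mapsto\Psi(\zeta g)$ is proportional to $\bar\zeta y(\zeta g)$. Fix three of the four points and let the fourth be $\zeta$. By bounded convergence,
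\[ y(\zeta g)\approx y_0+\zeta y_1+\zeta^2y_2, \]
where $y_0,y_1,y_2$ are the corresponding Fourier coefficients of the left side. Their entries have modulus at most $1$.

\emph{Step 3: $y_1\approx y_2\approx0$.}
The entries of $y=y(\zeta g)$ have modulus one. Comparing Fourier coefficients gives $\bar y_0\circ y_2\approx0$ and $\bar y_0\circ y_1+\bar y_1\circ y_2\approx0$. Hence $y_1\approx y_2\approx0$ outside the set $T=\{k:|(y_0)_k|<1/2\}$. Since $m(y_0)\ge1-O(1/t)$, we have $|T|=O(n/t)$.

The Hessian of $H$ in angles has norm $O(\sqrt n)$. By Proposition~\ref{p:near}(b), the gradient $2\Im(\bar y\circ By)$ therefore has squared norm $O(n^{3/4})$ with high probability. Outside $T$, we may replace $\bar y$ by $\bar y_0$ at an $\ell_1$-cost of $o(n)$, by the Cauchy--Schwarz inequality. Taking Fourier coefficients then gives
\begin{equation}\label{eq:l1}
\sum_{k\notin T}|(Bv)_k|=o(n)
\end{equation}
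in probability, where $v$ is the restriction of $y_1$ or of $y_2$ to $T$.

Now consider a fixed set $T$ and a fixed unit vector $v$ supported on it. The variables $(Wv)_k$ for $k\notin T$ are independent standard complex normals. The quantity $\min_{a\in\C}\sum_{k\notin T}|(Wv)_k+a|$ is a $\sqrt n$-Lipschitz function of them, and pairing the indices shows that its mean is at least $n/3$. So it exceeds $n/4$ except with probability $e^{-c'n}$, where $c'>0$ is absolute. For large $t$, we can take a union bound over all $T$ of size $O(n/t)$ and a $\frac1{24}$-net of vectors $v$. Using $\|W\|\le3\sqrt n$, we find that with high probability the quantity is at least $n/8$ for all such $T$ and $v$. Together with~\eqref{eq:l1}, this gives $\|v\|=o(\sqrt n)$. Thus $y(\zeta g)\approx y_0$.

\emph{Step 4: conclusion.}
Given $W$, expand $\Psi=\sum_{a,b}\Psi_{a,b}$ in complex Hermite polynomials of degree $a$ in $g$ and $b$ in $\bar g$. Let $\pi_{a,b}=\E|\Psi_{a,b}|^2$. Since $\Psi$ is real, $\pi_{a,b}=\pi_{b,a}$. The vector $\partial\Psi_{a,b}/\partial\bar g$ has mean square $b\pi_{a,b}$ and is multiplied by $\zeta^{a-b+1}$ under $g\mapsto\zeta g$. Step 3 therefore says that
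\[ \sum_{a\ne b-1}b\,\pi_{a,b}=o(1). \]
If $a+b\ge2$, then one of the pairs $(a,b)$ and $(b,a)$ occurs in this sum with weight at least $(a+b)/3$. Hence $\sum_{a+b\ge2}(a+b)\pi_{a,b}=o(1)$. This proves the expansion with $Y=\E_gy(g)/\sqrt{n+1}$. It also shows that $y(g)/\sqrt{n+1}-Y\to0$ in $L^2$, so $\|Y\|\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
Suppose that $\Pr(N\ge2)\to0$. By~\eqref{eq:profile} and Proposition~\ref{p:stable}, for each fixed $\zeta$,
\[ \psi_0(\zeta)=\E_g\Psi+2\Re\big(\bar\zeta(tm^*+g^HY)\big)+o(1)\quad\text{in }L^1 . \]
Maximizing over finer and finer finite grids of $\zeta$ gives
\[ E_{n+1}\ge\E\Psi+2\E|tm^*+\xi|-o(1). \]
By Propositions~\ref{p:near}(c) and~\ref{p:guerra}, for all large $n$,
\[ E_{n+1}-E_n\ge\E\varphi(m^*)-o(1)\ge\frac{E_n}n+\frac c2 . \]
Equivalently, $\frac{E_{n+1}}{n+1}-\frac{E_n}n\ge\frac c{2(n+1)}$. Summing over $n$ contradicts $E_n=O(n)$.
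\end{proof}

\section{Conclusion}
We have shown that the landscape of Problem~\eqref{QP} is benign, and that the GPM finds the MLE, for $\sigma^2\le(1-\epsilon)n/\log\log n$. This goes well past $\sigma^2=n/\log n$, which we identified as the exact point at which the SDR stops being tight. We have also shown that the landscape guarantee fails when $\sigma^2$ is any small constant multiple of $n$.

Two questions remain. The first is whether $\sigma^2=n/\log\log n$ is the exact threshold for a benign landscape. We conjecture that it is. The logarithm in~\eqref{eq:key}, which sets our threshold, is a truncated form of the divergent integral $\E|tm+\xi|^{-2}$ that drives Theorem~\ref{thm:neg}. This is only a heuristic, and Theorem~\ref{thm:neg} concerns fixed $t$ alone. The second question is whether the plain GPM, started exactly at $v_C$, reaches the MLE in polynomial time throughout the range of Theorem~\ref{thm:gpm}.

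\begin{thebibliography}{99}
\bibitem{ASS03} M.~Aizenman, R.~Sims, and S.~L. Starr. Extended variational principle for the Sherrington--Kirkpatrick spin-glass model. \emph{Phys. Rev. B}, 68:214403, 2003.
\bibitem{AT78} J.~R.~L. de Almeida and D.~J. Thouless. Stability of the Sherrington--Kirkpatrick solution of a spin glass model. \emph{J. Phys. A}, 11:983--990, 1978.
\bibitem{And55} T.~W. Anderson. The integral of a symmetric unimodal function over a symmetric convex set and some probability inequalities. \emph{Proc. Amer. Math. Soc.}, 6:170--176, 1955.
\bibitem{AW09} J.-M. Aza\"is and M.~Wschebor. \emph{Level Sets and Extrema of Random Processes and Fields}. Wiley, 2009.
\bibitem{BBS17} A.~S. Bandeira, N.~Boumal, and A.~Singer. Tightness of the maximum likelihood semidefinite relaxation for angular synchronization. \emph{Math. Program.}, 163:145--167, 2017.
\bibitem{BCNS22} D.~Belius, J.~\v{C}ern\'y, S.~Nakajima, and M.~Schmidt. Triviality of the geometry of mixed $p$-spin spherical Hamiltonians with external field. arXiv:2104.06345, 2021.
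\bibitem{Bor74} C.~Borell. Convex measures on locally convex spaces. \emph{Ark. Mat.}, 12:239--252, 1974.
\bibitem{Bou16} N.~Boumal. Nonconvex phase synchronization. \emph{SIAM J. Optim.}, 26:2355--2377, 2016.
\bibitem{Cha05} S.~Chatterjee. An error bound in the Sudakov--Fernique inequality. arXiv:math/0510424, 2005.
\bibitem{FL14} Y.~V. Fyodorov and P.~Le Doussal. Topology trivialization and large deviations for the minimum in the simplest random optimization. \emph{J. Stat. Phys.}, 154:466--490, 2014.
\bibitem{GZ21} C.~Gao and A.~Y. Zhang. Exact minimax estimation for phase synchronization. \emph{IEEE Trans. Inform. Theory}, 67:8236--8247, 2021.
\bibitem{Gue03} F.~Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.}, 233:1--12, 2003.
\bibitem{HS23} B.~Huang and M.~Sellke. Strong topological trivialization of multi-species spherical spin glasses. arXiv:2308.09677, 2023.
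\bibitem{JNRS10} M.~Journ\'ee, Yu.~Nesterov, P.~Richt\'arik, and R.~Sepulchre. Generalized power method for sparse principal component analysis. \emph{J. Mach. Learn. Res.}, 11:517--553, 2010.
\bibitem{LPP19} J.~D. Lee, I.~Panageas, G.~Piliouras, M.~Simchowitz, M.~I. Jordan, and B.~Recht. First-order methods almost always avoid strict saddle points. \emph{Math. Program.}, 176:311--337, 2019.
\bibitem{LYS17} H.~Liu, M.-C. Yue, and A.~M.-C. So. On the estimation performance and convergence rate of the generalized power method for phase synchronization. \emph{SIAM J. Optim.}, 27:2426--2446, 2017.
\bibitem{McR25} A.~D. McRae. Benign landscapes for synchronization on spheres via normalized Laplacian matrices. arXiv:2503.18801, 2025.
\bibitem{SY10} A.~Sharma and A.~P. Young. The de Almeida--Thouless line in vector spin glasses. arXiv:1003.5599, 2010.
\bibitem{Shu87} M.~Shub. \emph{Global Stability of Dynamical Systems}. Springer, 1987.
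\bibitem{Sin11} A.~Singer. Angular synchronization by eigenvectors and semidefinite programming. \emph{Appl. Comput. Harmon. Anal.}, 30:20--36, 2011.
\bibitem{Ton02} F.~L. Toninelli. About the Almeida--Thouless transition line in the Sherrington--Kirkpatrick mean-field spin glass model. \emph{Europhys. Lett.}, 60:764--767, 2002.
\bibitem{Zha25} A.~Y. Zhang. Tightness of SDP and Burer--Monteiro factorization for phase synchronization in high-noise regime. arXiv:2510.01522, 2025.
\bibitem{ZB18} Y.~Zhong and N.~Boumal. Near-optimal bounds for phase synchronization. \emph{SIAM J. Optim.}, 28:989--1016, 2018.
\end{thebibliography}
\end{document}
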